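\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\bfc}{\mathbf{c}}
\newcommand{\bfd}{\mathbf{d}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\bfC}{\mathbf{C}}
\newcommand{\si}{\mathsf{i}}
\newcommand{\so}{\mathsf{o}}
\newcommand{\sfp}{\mathsf{p}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sT}{\mathsf{T}}
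\newcommand{\sm}{\mathrm{sm}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Str}{\operatorname{Str}}
\newcommand{\im}{\operatorname{im}}

\title{Exponential growth of the instantons of Morse forms}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let $X$ be a vector field with Morse-type zeros and a Lyapunov closed 1-form $\eta$ on a closed manifold. Novikov's exponential growth conjecture, in Arnold's strong form, predicts that at most $e^{CT}$ instantons $\gamma$ of $X$ satisfy $|\int_\gamma\eta|\le T$. This bound, and its analogue for the volume of the unstable manifolds, were known to hold after a $C^0$-small perturbation of $X$. Burghelea and Haller conjectured that a $C^1$-small perturbation is enough for the volume bound. We prove that a $C^\infty$-small perturbation is enough for both bounds, in every dimension, and that it also gives an exponential bound for the number of closed orbits. For any Morse form, the Riemannian metrics whose gradient has these properties are $C^\infty$-dense. Smooth finite-parameter families of such vector fields, fixed around the zeros, can be approximated by families where almost every member has them. As an application, for a dense set of metrics of standard form around the zeros, Witten's small complex is the sum of the Novikov complex, and, in the oriented acyclic case, the zeta invariant of $\eta$ is given by convergent series over instantons and closed orbits.
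\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{s: intro}

\subsection{Instantons of Morse forms}\label{ss: intro instantons}

Consider a Morse form $\eta$ and a Riemannian metric $g$ on a closed manifold $M$ of dimension $n$. Novikov \cite{Novikov1981} associated to these data a complex generated by the zeros of $\eta$, whose differential counts the instantons of $-\eta^\sharp$. If $\eta$ is not exact, there may be infinitely many instantons, and the count is only a formal series. On the analytic side, Witten's perturbation $d_z=d+z\,{\eta\wedge}$ ($z=\mu+i\nu\in\C$) has a finite dimensional small subcomplex for $\mu\gg0$, which ought to be the sum of that series. The obstacle is that the series may not converge. Thus \'Alvarez L\'opez, Kordyukov and Leichtnam \cite{AKL-zeta} study the small complex and the zeta invariant of $\eta$ with the help of an auxiliary vector field, which is the gradient of a function, and therefore has finitely many instantons and no closed orbits. The present paper deals with the convergence problem itself.

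It is convenient to take any closed real 1-form $\eta$ and any smooth vector field $X$, with zero set $\XX$, such that:
\begin{enumerate}[{\rm(a)}]
\item\label{a: Lyapunov} $\eta$ is \emph{Lyapunov} for $X$; i.e., $\eta(X)<0$ on $M\setminus\XX$; and
\item\label{a: linear} around every zero, there are coordinates where $X=\sum_i\lambda_ix_i\,\partial/\partial x_i$, for nonzero real numbers $\lambda_i$ with rational ratios.
\end{enumerate}
The \emph{index} $\ind(p)$ of $p\in\XX$ is the number of positive $\lambda_i$, and $p$ is of \emph{Morse type} if every $\lambda_i$ is $\pm1$. Let $W^+_p$ and $W^-_p$ be the stable and unstable manifolds of $p$, with the metrics induced by some metric on $M$. Let $h_p^\pm$ be the primitive of $\eta$ on $W_p^\pm$ that vanishes at $p$. An \emph{instanton} is an orbit from a zero of some index $k$ to a zero of index $k-1$. If $\gamma$ is an instanton, or a closed orbit traversed once, we write $\eta(\gamma)=\int_\gamma\eta$. The following properties are our subject:
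\begin{enumerate}[{\rm(a)}]
\setcounter{enumi}{2}
\item\label{a: Smale} $X$ is \emph{Smale}; i.e., $W^-_p$ is transverse to $W^+_q$ for all $p,q\in\XX$;
\item\label{a: simple} every closed orbit $c$ is \emph{simple}; i.e., its linearized return map $P_c$ satisfies $\det(1-P_c^k)\ne0$ for all $k\ge1$;
\item\label{a: volume} there is some $C>0$ so that, for all $p\in\XX$ and $T\ge1$, the subset $\{|h_p^\pm|\le T\}$ of $W_p^\pm$ has volume at most $e^{CT}$; and
\item\label{a: count} there is some $C>0$ so that, for all $T\ge1$, there are at most $e^{CT}$ instantons and closed orbits $\gamma$ with $|\eta(\gamma)|\le T$.
\end{enumerate}
The Kupka--Smale theorem gives~\ref{a: Smale} and~\ref{a: simple} after a small perturbation. Then the quantities in~\ref{a: volume} and~\ref{a: count} are finite for every $T$, but that theorem says nothing about their growth.

Novikov conjectured an exponential bound for the algebraic count of instantons \cite{Novikov1993}. Arnold \cite{Arnold1990} recorded a stronger version, about the total number of instantons of a generic gradient. Pajitnov proved that the Novikov incidence coefficients are rational functions for a $C^0$-generic gradient \cite{Pajitnov1998}, and that Arnold's version holds for a $C^0$-dense set of gradients \cite{Pajitnov1996}; the variants of the conjecture are discussed in \cite{Pajitnov1999}. Burghelea and Haller \cite{BH2001,BH2008} showed that exponential growth of the volume of the unstable manifolds is what is needed to extend the Witten--Helffer--Sj\"ostrand theory to $X$. Using Pajitnov's work, they proved that this growth condition is $C^0$-dense \cite[Theorem~2]{BH2008}, and they conjectured that it is $C^1$-dense among the vector fields with Morse-type zeros and a Lyapunov form, together with~\ref{a: Smale} and~\ref{a: simple}, and without changing $X$ around $\XX$ \cite[Conjecture~1]{BH2008}.

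\subsection{Density of exponential growth}\label{ss: intro density}

The first main theorem proves that conjecture, with the $C^\infty$ topology instead of the $C^1$ topology.

\begin{thm}\label{t: fields}
Let $X$ be a vector field on a closed manifold satisfying~\ref{a: Lyapunov} and~\ref{a: linear}. Every $C^\infty$-neighborhood of $X$ contains a smooth vector field that agrees with $X$ around $\XX$ and satisfies~\ref{a: Lyapunov}--\ref{a: count}.
\end{thm}

The growth condition of \cite{BH2008} refers to the intrinsic balls of $W^-_p$ centered at $p$. It follows from~\ref{a: volume} because $h_p^-$ is Lipschitz.

The second main theorem is about Riemannian gradients, which is the original setting of Novikov and Arnold. We say that $g$ is \emph{standard} if it is Euclidean in some Morse coordinates around every zero of $\eta$.

\begin{thm}\label{t: metrics}
Let $\eta$ be a Morse form on a closed manifold. The metrics for which $-\eta^\sharp$ satisfies~\ref{a: Smale}--\ref{a: count} are $C^\infty$-dense in the space of all Riemannian metrics. A standard metric can be approximated by such metrics without changing it around the zeros of $\eta$.
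\end{thm}

Arnold proposed to understand genericity in terms of Lebesgue measure in finite-parameter families. The third main theorem gives the conjecture in this sense for a dense set of families. Let $Q$ be a compact cube of any dimension. Theorem~\ref{t: fields} is the case where $Q$ is a point.

\begin{thm}\label{t: families}
Let $X_t$ {\rm(}$t\in Q${\rm)} be a smooth family of vector fields on a closed manifold, satisfying~\ref{a: Lyapunov} and~\ref{a: linear} with the same $\eta$. Suppose they have the same zero set $\XX$ and agree on a neighborhood of it. Then this family is a $C^\infty$-limit of smooth families $X'_t$ such that every $X'_t$ satisfies~\ref{a: Lyapunov} and agrees with $X_t$ around $\XX$, and $X'_t$ satisfies~\ref{a: Smale}--\ref{a: count} for almost every $t\in Q$.
\end{thm}

\begin{rem}\label{r: scope}
These are density theorems. We do not claim the bounds for all gradients, for analytic ones, or for a residual set. In fact, by a theorem of Kaloshin \cite{Kaloshin2000}, the bound for closed orbits fails on residual subsets of certain $C^r$-open sets ($2\le r<\infty$), already for suspension flows.
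\end{rem}

\begin{rem}\label{r: foliated}
Suppose $\eta$ has no zeros. The vector fields $Z$ with $\eta(Z)=1$ generate foliated flows of the foliation $\ker\eta$, and the period of a closed orbit $c$ is $\eta(c)$. Apply Theorem~\ref{t: fields} to $-Z$ and rescale. It follows that a $C^\infty$-dense set of these flows have simple closed orbits and a zeta function whose Euler product converges absolutely on a half-plane. These are the hypotheses (A1) and (A2) used in \cite{AKM} for Deninger's determinant formula.
\end{rem}

\subsection{Zeta invariants and closed orbits}\label{ss: intro zeta}

Let $\eta$ be a Morse form and $g$ a standard metric such that $X=-\eta^\sharp$ satisfies~\ref{a: Smale}--\ref{a: count}. By Theorem~\ref{t: metrics}, these metrics are dense among the standard ones. Let $\delta_z=d_z^*$ and $\Delta_z=d_z\delta_z+\delta_zd_z$. The \emph{small complex} $E_{z,\sm}$ is spanned by the eigenforms of $\Delta_z$ with eigenvalue in $[0,1]$. The \emph{zeta invariant} $\zeta(1,z)$ of \cite{AKL-zeta} is the value at $s=1$ of the meromorphic extension of $\Str({\eta\wedge}\,\delta_z\Delta_z^{-s})$, where the kernel of $\Delta_z$ is omitted.

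Orient the unstable manifolds, which gives a sign $\epsilon(\gamma)$ to every instanton. Let $\bfC^\bullet=\C^\XX$, graded by the index, with canonical base $\bfe_p$. For $q\in\XX$ and a differential form $\alpha$, set
\begin{equation}\label{bfd_z}
\bfd_z\bfe_q=\sum_p\sum_\gamma\epsilon(\gamma)\,e^{z\eta(\gamma)}\,\bfe_p\;,\qquad
\Phi_z(\alpha)=\sum_p\bigg(\int_{W^-_p}e^{zh_p^-}\alpha\bigg)\bfe_p\;,
\end{equation}
where $\gamma$ runs over the instantons from $p$ to $q$. Let $\bfd_z^{-1}$ be the inverse of $\bfd_z:\im\bfd_z^*\to\im\bfd_z$, extended by zero on $(\im\bfd_z)^\perp$. Let $\epsilon_c(k)$ be the sign of $\det(1-P_c^k)$.

\begin{thm}\label{t: zeta}
With the above hypotheses, the following holds for $\mu\gg0$ and all $\nu$.
\begin{enumerate}[{\rm(i)}]
\item\label{i: iso} The sums and integrals of~\eqref{bfd_z} are absolutely convergent, and $\Phi_z:(E_{z,\sm},d_z)\to(\bfC^\bullet,\bfd_z)$ is an isomorphism of complexes.
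\item\label{i: formula} If $M$ is connected and oriented, and the Novikov numbers of $[\eta]$ vanish, then there is a real constant $\bfc$ such that
\[
\zeta(1,z)=\bfc+\Str\big((\partial_z\bfd_z)\,\bfd_z^{-1}\big)+\sum_c\eta(c)\sum_{k\ge1}\epsilon_c(k)\,e^{kz\eta(c)}\;.
\]
Here $c$ runs over the closed orbits of $X$, and the series is absolutely convergent.
\end{enumerate}
\end{thm}

For real $z$, the implication from exponential growth to~\ref{i: iso} is \cite[Theorem~4]{BH2001}. Part~\ref{i: formula} is the counterpart for $\zeta(1,z)$ of the torsion formula of \cite[Theorem~3$'$]{BH2008}. What is new is that their growth hypothesis is now available on a $C^\infty$-dense set.

\subsection{Ideas of the proofs of Theorems~\ref{t: fields}--\ref{t: zeta}}\label{ss: intro ideas}

The starting point is the method of Artin and Mazur \cite{ArtinMazur1965}: approximate by algebraic maps and apply B\'ezout's theorem. We cut $M$ along level sets of a circle-valued Lyapunov function. An orbit becomes a chain of passages through the cut manifold, joined by a gluing diffeomorphism. The passage close to a zero takes arbitrarily long and has unbounded derivative, but it is polynomial after a weighted blow-up (Section~\ref{s: gluing}). As in \cite{Gromov2003}, volumes are estimated on the space of chains. Three difficulties have to be overcome.

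First, we need transversality for chains of all lengths, while the degree of the gluing map stays fixed. An orbit may cross the gluing hypersurface many more times than there are parameters, so the usual perturbation argument is not available. We give the gluing map by implicit equations of fixed bidegree, and prove that generic equations make all chains transverse at once (Proposition~\ref{p: transversality}). The proof uses a degeneration in the spirit of Viro's patchworking \cite{Viro}. A result of this kind for periodic points of polynomial maps was obtained by Kaloshin \cite{Kaloshin1999} in a different way.

Second, the local model at a zero must be joined to an algebraic approximation of the rest of the passage, and a $C^\infty$ cutoff function cannot be semialgebraic. We use an infinite convolution of step functions, like in \cite[Section~1.3]{Hormander}, whose widths decrease very fast. It is a polynomial of degree $O(l)$ outside a thin set $N_l$.

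Third, the high degrees must not spoil B\'ezout's bound. By the transversality result, a chain meets the knots of a piecewise polynomial cutoff at most $n-1$ times, whatever its length. So the widths can be chosen so that $N_l$ is visited at most $n$ times in $2^l$ steps. (A similar use of general position appears in \cite{Lindenstrauss1995}.) Hence the product of the degrees met along a chain is exponential in its length (Section~\ref{s: growth}).

The proofs of Theorems~\ref{t: fields}--\ref{t: families} are completed in Section~\ref{s: proofs}, using two elementary lemmas on metrics placed in Appendix~\ref{s: metrics}. Theorem~\ref{t: zeta} is proved in Section~\ref{s: zeta}.

\section{Passages and gluing maps}\label{s: gluing}

In Sections~\ref{s: gluing},~\ref{s: models} and~\ref{s: growth}, we fix a family $X_t$ as in Theorem~\ref{t: families}, and $X$ denotes one of its members. The letter $C$ denotes positive constants, which may change from one line to another.

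\subsection{Preliminaries on Lyapunov forms}\label{ss: Lyapunov}

\begin{lem}\label{l: f}
There is a smooth map $f:M\to\R/\Z$, injective on $\XX$, such that $df$ is Lyapunov for every $X_t$ and is a positive constant multiple of $\eta$ around $\XX$.
\end{lem}

\begin{proof}
Represent a base of $H^1(M,\R)$ by closed forms that vanish around the finite set $\XX$. Adding to $\eta$ a small linear combination of them, we get a form with rational periods. By compactness, it is still Lyapunov for every $X_t$. A positive multiple of this form is $df$ for some $f:M\to\R/\Z$. Finally, add to $f$ a small function which is locally constant around $\XX$.
\end{proof}

Choose a nonempty finite set of regular values of $f$ so that every complementary arc contains at most one point of $f(\XX)$. Let $\Sigma$ be its preimage. Let $X'$ be any vector field that agrees with $X$ around $\XX$ and has both $\eta$ and $df$ as Lyapunov forms. Then $\eta(X')/df(X')$ is bounded above and below by positive constants. So, for some $C$ depending on $X'$, every piece of orbit $\gamma$ of $X'$ satisfies
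\begin{equation}\label{crossings}
\#\{\text{crossings of $\gamma$ with $\Sigma$}\}\le C\,(|\eta(\gamma)|+1)\;.
\end{equation}

\subsection{The space of passages}\label{ss: passages}

Let $W$ be the compact manifold obtained by cutting $M$ along $\Sigma$. Its boundary consists of two copies of $\Sigma$: the field $X$ enters through $\Sigma^+$ and leaves through $\Sigma^-$. We regard $f$ as a real function on $W$. A nonconstant orbit of $X$ in $W$ runs from $\Sigma^+$ to $\Sigma^-$, or from $\Sigma^+$ to a zero, or from a zero to $\Sigma^-$. The orbits that end or start at $p\in\XX$ meet the boundary in spheres $S_p^+\subset\Sigma^+$ and $S_p^-\subset\Sigma^-$. The remaining orbits define a diffeomorphism
\[
\sigma:\Sigma^+\setminus\bigcup_pS_p^+\to\Sigma^-\setminus\bigcup_pS_p^-\;.
\]
If $\ind(p)$ is $0$ or $n$, then one of the spheres $S_p^\pm$ is empty, and the other one is open and closed in $\partial W$.

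By~\ref{a: linear}, around a zero $p$ of index $k$, there are coordinates $(x^-,x^+)\in\R^k\times\R^{n-k}$ such that
\[
X=c\,\bigg(\sum_i\alpha_ix_i^-\frac{\partial}{\partial x_i^-}-\sum_j\beta_jx_j^+\frac{\partial}{\partial x_j^+}\bigg)\;,
\]
with $c>0$ and integers $\alpha_i,\beta_j\ge2$. (Replace $c$ with $c/2$ if needed.) After rescaling, the chart contains the box $\{|x^-|\le1,\ |x^+|\le1\}$, and this box lies in the interior of $W$. We write $\tau^\alpha u=(\tau^{\alpha_i}u_i)_i$ and $\tau^\beta v=(\tau^{\beta_j}v_j)_j$.

Suppose $0<k<n$. For $u\in\Sph^{k-1}$, $v\in\Sph^{n-k-1}$ and $0<\tau<1$, the orbit that enters the box at $(\tau^\alpha u,v)$ leaves it at $(u,\tau^\beta v)$. In between, it consists of the points
\begin{equation}\label{box}
\big(\tau_1^\alpha u,\tau_2^\beta v\big)\qquad(\tau_1\tau_2=\tau,\quad 0<\tau_1,\tau_2\le1)\;.
\end{equation}
For $0<\delta<1$ small enough, we have $f>f(p)$ on $\{|x^-|\le\delta,\ |x^+|=1\}$ and $f<f(p)$ on $\{|x^-|=1,\ |x^+|\le\delta\}$. The flow carries these hypersurfaces to $\Sigma^+$ and $\Sigma^-$. This gives embeddings onto tubular neighborhoods of $S_p^+$ and $S_p^-$,
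\[
e_p^+:D^k_\delta\times\Sph^{n-k-1}\to\Sigma^+\;,\qquad e_p^-:\Sph^{k-1}\times D^{n-k}_\delta\to\Sigma^-\;,
\]
where $D_\delta$ denotes a closed disk of radius $\delta$. We use the same $\delta$ for all zeros. Let
\begin{equation}\label{rho}
\rho^+(\tau,u,v)=e_p^+(\tau^\alpha u,v)\;,\qquad\rho^-(\tau,u,v)=e_p^-(u,\tau^\beta v)\qquad(|\tau|<\delta)\;.
\end{equation}
Then $\sigma\rho^+=\rho^-$ for $0<\tau<\delta$.

For every zero with $0<k<n$, attach the collar $[0,\delta)\times\Sph^{k-1}\times\Sph^{n-k-1}$ to $\Sigma^+\setminus\bigcup_pS_p^+$, using $\rho^+$ on $\{\tau>0\}$. We get a compact $(n-1)$-manifold with boundary, $R$, called the \emph{space of passages}. There are smooth maps $\rho^\pm:R\to\Sigma^\pm$, given by~\eqref{rho} on the collars. They restrict to diffeomorphisms of the interior $\mathring R$ onto $\Sigma^\pm\setminus\bigcup_pS_p^\pm$, and $\sigma\rho^+=\rho^-$ on $\mathring R$. Extend $\tau$ to a continuous function on $R$, with value $\delta$ outside the collars. Fix Riemannian metrics on $R$, $W$ and the spheres $S_p^\pm$.

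\begin{lem}\label{l: saturation}
There is some $C$ with the following property. Let $Y$ be an injectively immersed $C^1$ submanifold of dimension $e$, either of $\mathring R$ or of some $S_p^\pm$. Then the union of the orbits of $X$ in $W$ through $\rho^+(Y)$, or through $Y$ in the second case, has $(e+1)$-dimensional volume at most $C\vol(Y)$.
\end{lem}

\begin{proof}
It is enough to cover these orbits by a bounded number of maps with uniformly bounded derivative, defined on subsets of $Y\times[0,1]$. This is clear for the orbits given by $\{\tau\ge\delta/2\}$, which cross $W$ in bounded time. For the other orbits, it is clear outside the box, where the time is bounded and depends smoothly on the point of $R$ or $S_p^\pm$.

In the box, the orbits through $S_p^\pm$ are parametrized by $(0,\tau_2^\beta v)$ and $(\tau_1^\alpha u,0)$. The remaining orbits are given by~\eqref{box}. On the part where $\tau_1\ge\tau_2$, take $\tau_1$ as the additional parameter, so that $\tau_2=\tau/\tau_1$. Since $\beta_j\ge2$, we have $\tau_2^{\beta_j-1}\le\tau_1$, and therefore
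\[
\big|d\big(\tau_2^{\beta_j}\big)\big|\le\beta_j\,\tau_2^{\beta_j-1}\,\frac{|d\tau|+\tau_2|d\tau_1|}{\tau_1}\le\beta_j\,(|d\tau|+|d\tau_1|)\;.
\]
The part where $\tau_2\ge\tau_1$ is symmetric.
\end{proof}

\subsection{Gluing maps}\label{ss: gluing maps}

Let $\iota:\Sigma^-\to\Sigma^+$ be the canonical identification. Suppose that a diffeomorphism $\Psi$ of $W$ preserves $f$ and maps the orbits of $X$ to the orbits of another vector field $X'$ of $M$. Then we say that $X'$ has the \emph{gluing map} $\kappa=\Psi^{-1}\iota\Psi:\Sigma^-\to\Sigma^+$. Thus, up to $\Psi$, the orbits of $X'$ are obtained by joining orbits of $X$ in $W$ by means of $\kappa$.

\begin{lem}\label{l: gluing}
The fields $X_t$ have gluing maps $\kappa_t$ that depend smoothly on $t$. Let $r\ge1$, and let $\kappa'_t$ be a smooth family which is close enough to $\kappa_t$ in the $C^r$ topology on $Q\times\Sigma^-$. Then the maps $\kappa'_t$ are gluing maps of a smooth family $X'_t$, as $C^r$-close to $X_t$ as desired. It agrees with $X_t$ around $\XX$, and has $\eta$ and $df$ as Lyapunov forms.
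\end{lem}

\begin{proof}
Consider a component of $W$ with a zero $p$. Let $U$ be the set of points with $|f-f(p)|<\epsilon$ that lie on orbits of $X$ passing at distance less than $\epsilon$ from $p$. For $\epsilon$ small, all $X_t$ agree on $U$. Every orbit of $X_t$ in this component meets $U\cup f^{-1}(f(p))$. Define $\Psi_t$ as the identity on this set, and extend it by requiring that it preserves $f$ and maps orbits of $X$ to orbits of $X_t$. Locally, $\Psi_t$ is obtained by flowing for a bounded time along $X$ and $X_t$. So it is a diffeomorphism, and it depends smoothly on $t$. On a component without zeros, start with the identity on any level set. This defines $\kappa_t$.

The diffeomorphism $\theta_t=\Psi_t\kappa_t(\kappa'_t)^{-1}\Psi_t^{-1}$ of $\Sigma^+$ is $C^r$-close to the identity. Take a collar $\Sigma^+\times[0,\epsilon]$ where $X_t$ is a positive multiple of $\partial_s$, and the second coordinate $s$ is $-f$ up to a locally constant function. By geodesic interpolation, join $\theta_t$ to the identity by a $C^r$-small isotopy $\theta_{t,s}$, stationary near $s=0$ and $s=\epsilon$. Let $\Xi_t(w,s)=(\theta_{t,s}(w),s)$, extended by the identity outside the collar. Define $X'_t$ by replacing $\partial_s$ with $(\Xi_t)_*\partial_s$. It agrees with $X_t$ near both ends of the collar, and so it is a smooth vector field on $M$, which is $C^r$-close to $X_t$. The diffeomorphism $\Xi_t\Psi_t$ shows that it has the gluing map $\kappa'_t$. The Lyapunov conditions are open on the compact collar.
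\end{proof}

\section{Algebraic chains}\label{s: algebraic}

\subsection{Preliminaries on Nash manifolds}\label{ss: Nash}

A \emph{Nash manifold} is a semialgebraic smooth submanifold of some Euclidean space. It has finitely many connected components. A \emph{Nash map} is a smooth semialgebraic map. We use the following facts \cite[Sections~8.4,~8.9 and~14.1]{BCR}.
\begin{enumerate}[{\rm(N1)}]
\item\label{N: Nash} Every closed smooth manifold is diffeomorphic to a Nash submanifold of $\R^m$, for all large $m$.
\item\label{N: tube} A compact Nash submanifold has a bounded semialgebraic tubular neighborhood whose nearest point retraction is a Nash submersion.
\item\label{N: AM} (Artin--Mazur) Given finitely many Nash functions on a connected Nash manifold $V$, there is a Nash diffeomorphism of $V$ onto an open subset of a nonsingular irreducible real algebraic set that transforms them into coordinate functions.
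\end{enumerate}

\subsection{Transversality for fixed degree}\label{ss: transversality}

Fix $m,D\ge1$. Let $\PP_D$ be the vector space of polynomial maps $F:\R^m\times\R^m\to\R^m$ such that $F(x,y)$ has degree at most $D$ in $x$ and degree at most $D$ in $y$. A \emph{site} is a Nash manifold $V$ with two Nash maps $\si,\so:V\to\R^m$, its input and its output. For sites $V_0,\dots,V_j$ ($j\ge1$) and $F\in\PP_D$, define
\begin{equation}\label{E_F}
E_F:V_0\times\dots\times V_j\to\R^{mj}\;,\qquad E_F(v_0,\dots,v_j)=\big(F(\so(v_{i-1}),\si(v_i))\big)_{i=1}^j\;.
\end{equation}
The \emph{cyclic} version of $E_F$ is defined on $V_1\times\dots\times V_j$ by the same formula, with $v_0=v_j$. The same $F$ is used in all $j$ equations, and $j$ may be much larger than $\dim\PP_D$.

\begin{prop}\label{p: transversality}
For every finite sequence of sites and almost every $F\in\PP_D$, zero is a regular value of $E_F$. The same is true for the cyclic version.
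\end{prop}

\begin{proof}
The argument is the same in both cases. We can assume the sites are connected. By~\ref{N: AM}, each of them is open in a nonsingular real algebraic set on which $\si$ and $\so$ are polynomial. By resolution of singularities \cite{Hironaka1964}, the nonsingular part of its complexification is open in a smooth projective variety $\overline V_i$, where $\si$ and $\so$ extend to morphisms to $\C P^m$.

After homogenization, an element $F\in\PP_D\otimes\C$ consists of $m$ forms of bidegree $(D,D)$, and $E_F$ becomes a section of a sum of line bundles over $\prod_i\overline V_i$. Call $F$ \emph{singular} if this section has a zero where its differential is not surjective. Since $\prod_i\overline V_i$ is projective, the singular $F$ form a Zariski closed set. If this set is proper, then its real points have measure zero, and the result follows. So it is enough to find one nonsingular complex $F$.

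Let $N=2\max_i\dim\overline V_i$. Choose homogeneous forms $A_{k,l}$ and $B_{k,l}$ of degree $D$ on $\C P^m$, for $1\le k\le m$ and $0\le l\le N$. Their pull-backs by $\so$ and $\si$ belong to linear systems without base points. By repeated use of Bertini's theorem, for a generic choice we have the following:
\begin{equation}\label{Bertini}
\parbox{0.82\textwidth}{at every point of every $\overline V_i$, those sections among the $A_{k,l}\circ\so$ and $B_{k,l}\circ\si$ that vanish have linearly independent differentials.}
\end{equation}
Let $F^\epsilon$ have the components
\[
F^\epsilon_k(x,y)=\sum_{l=0}^N\epsilon^lA_{k,l}(x)B_{k,l}(y)\;.
\]
We claim that $F^\epsilon$ is nonsingular for all small $\epsilon\ne0$.

Otherwise there is a sequence of nonzero numbers $\epsilon\to0$, and corresponding zeros $v^\epsilon$ of $E_{F^\epsilon}$ with non-surjective differential, converging to some point $v^0$. Index the $mj$ components of $E_{F^\epsilon}$ by pairs $\lambda=(i,k)$, and trivialize the line bundles around $v^0$. Then
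\[
E_\lambda=\sum_{l=0}^Nt_{\lambda,l}\;,\qquad t_{\lambda,l}=\epsilon^l\,A_{k,l}(\so(v_{i-1}))\,B_{k,l}(\si(v_i))\;.
\]
Each of the factors $A_{k,l}(\so(v_{i-1}))$ and $B_{k,l}(\si(v_i))$ occurs in exactly one term $t_{\lambda,l}$. By~\eqref{Bertini}, the factors that vanish at $v^0$ form part of a system of local coordinates on $\prod_i\overline V_i$. Hence every $t_{\lambda,l}$ is the product of $\epsilon^l$, at most two of these coordinates, and a function that does not vanish at $v^0$.

At most $N$ factors of $E_\lambda$ vanish at $v^0$. So there is a least index $l(\lambda)$ such that both factors of $t_{\lambda,l(\lambda)}$ are nonzero at $v^0$. Let $T_\lambda=\max_l|t_{\lambda,l}(v^\epsilon)|$. We have $T_\lambda\ge c|\epsilon|^{l(\lambda)}$ for some $c>0$. Therefore the terms with $l>l(\lambda)$ are $o(T_\lambda)$ at $v^\epsilon$. Since $E_\lambda(v^\epsilon)=0$, some term with $l<l(\lambda)$ has modulus at least $T_\lambda/(2N)$ at $v^\epsilon$. After passing to a subsequence, its index $l'(\lambda)$ is constant. By the minimality of $l(\lambda)$, this term has a factor $w_\lambda$ that vanishes at $v^0$.

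Consider the vector field $\vartheta_\lambda=w_\lambda\,\partial/\partial w_\lambda$ in the above coordinates. At $v^\epsilon$, it multiplies $t_{\lambda,l'(\lambda)}$ by $1+o(1)$, and it multiplies every other term, of any of the equations, by $o(1)$. Thus, at $v^\epsilon$,
\[
\frac{\vartheta_\lambda E_{\lambda'}}{T_{\lambda'}}=\delta_{\lambda\lambda'}\,\frac{t_{\lambda,l'(\lambda)}}{T_\lambda}+o(1)\;.
\]
This is a small perturbation of a diagonal matrix whose entries have modulus in $[1/(2N),1]$, and so it is invertible for small $\epsilon$. Hence the differentials $dE_\lambda$ are independent at $v^\epsilon$, a contradiction.
\end{proof}

\subsection{The number of nondegenerate solutions}\label{ss: Bezout}

A solution of a system of equations on a manifold is called \emph{nondegenerate} if the differential of the system is injective there.

\begin{lem}\label{l: Bezout}
Fix a finite list of Nash manifolds, and finitely many Nash functions on each of them. There is some $C$ with the following property. Let $V_0,\dots,V_j$ belong to the list. Consider a system of equations on $V_0\times\dots\times V_j$, given by polynomials of degrees at most $d_1,\dots,d_s\ge1$ in the fixed functions. Then it has at most $C^{j+1}d_1\cdots d_s$ nondegenerate solutions.
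\end{lem}

\begin{proof}
Apply~\ref{N: AM} to every connected component of every manifold of the list. A nondegenerate solution becomes an isolated complex solution of a polynomial system on one of at most $C^{j+1}$ products of affine varieties. The degree of such a product is the product of the degrees of its factors. So the result follows from B\'ezout's inequality for the isolated points of an intersection \cite{Heintz1983}, \cite[Section~12.3]{Fulton}.
\end{proof}

\section{Piecewise algebraic gluing maps}\label{s: models}

\subsection{Nash embeddings of the boundary}\label{ss: embeddings}

\begin{lem}\label{l: embeddings}
For some $m$, the manifolds $\Sigma^+$ and $\Sigma^-$ can be embedded in $\R^m$ as Nash submanifolds so that all maps $e_p^\pm$ are Nash.
\end{lem}

\begin{proof}
Embed $\Sigma^+$ using~\ref{N: Nash}. The maps $e_p^+$ have disjoint images. Approximate them in the $C^1$ topology by polynomial maps, followed by the retraction of~\ref{N: tube}. We get Nash embeddings isotopic to the $e_p^+$. By the isotopy extension theorem, a diffeomorphism of $\Sigma^+$ transforms the $e_p^+$ into these Nash embeddings. Compose the embedding of $\Sigma^+$ with this diffeomorphism. The case of $\Sigma^-$ is the same.
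\end{proof}

Fix such embeddings, and Nash retractions $\pi^\pm:U^\pm\to\Sigma^\pm$ as in~\ref{N: tube}. Now the spheres $S_p^\pm$ are Nash submanifolds, and the maps~\eqref{rho} are Nash. No compatibility between the two embeddings is required.

\subsection{Approximation of the passage and the gluing map}\label{ss: approximation}

Fix $r\ge2$. A \emph{spline} is a $C^r$ function on $\R$ that is polynomial on every component of the complement of a finite set, whose points are called its \emph{knots}. Choose a spline $\chi_0:\R\to[0,1]$, with set of knots $K_0\subset[\delta/4,\delta/2]$, which is $0$ on $(-\infty,\delta/4]$ and $1$ on $[\delta/2,\infty)$. Let $d_0\ge1$ bound the degrees of its pieces. Let $\fC$ be the set of $C^r$ functions $\chi:\R\to[0,1]$ such that
\[
\chi=0\ \text{on}\ (-\infty,\delta/4]\;,\qquad\chi=1\ \text{on}\ [3\delta/4,\infty)\;,\qquad\|\chi\|_{C^r}\le\|\chi_0\|_{C^r}\;.
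\]

Take a polynomial map $P:\R^m\to\R^m$ such that $P\rho^+$ is $C^r$-close to $\rho^-$ on the compact set $\{\tau\ge\delta/8\}\subset\mathring R$. For $\chi\in\fC$, define
\begin{equation}\label{rho_chi}
\rho^-_\chi=\pi^-\big((1-\chi(\tau))\,\rho^-+\chi(\tau)\,P\rho^+\big):R\to\Sigma^-\;.
\end{equation}
This map agrees with $\rho^-$ on $\{\tau\le\delta/4\}$. Hence $\rho^-_\chi=\omega_\chi\rho^-$ for a map $\omega_\chi:\Sigma^-\to\Sigma^-$ which is the identity around all spheres $S_p^-$. By the choice of $P$, we can make $\omega_\chi$ as $C^r$-close to the identity as desired, uniformly in $\chi\in\fC$. In particular, it is a diffeomorphism. It is $C^\infty$ if $\chi$ is $C^\infty$.

Next, approximate $\kappa_t(x)$ in the $C^r$ topology on $Q\times\Sigma^-$ by a polynomial map $P_t(x)$ of $(t,x)$ with values in $\R^m$. Let $D\ge1$ bound its degree. Set
\[
F_t(x,y)=y-P_t(x)\;,\qquad\OO=\{\,F_t+G\mid t\in Q,\ G\in\PP_D,\ |G|<\epsilon\,\}\;.
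\]
Thus $\OO$ is a bounded open subset of $\PP_D$. If $\epsilon$ is small, then, for $F\in\OO$ and $x\in\Sigma^-$, the map $F(x,\cdot)$ is $C^1$-close to a translation on a fixed ball containing $U^+$. So it has a unique zero $y_F(x)$ in $U^+$, which is nondegenerate. Let
\[
\kappa_F=\pi^+\circ y_F:\Sigma^-\to\Sigma^+\;.
\]
It depends smoothly on $F$. We choose $P$, $P_t$ and $\epsilon$ so that the family
\begin{equation}\label{kappa'}
\kappa'_t=\kappa_{F_t+G}\circ\omega_\chi
\end{equation}
is as $C^r$-close to $\kappa_t$ as desired, for all $\chi\in\fC$ and $|G|<\epsilon$.

\subsection{Chain spaces}\label{ss: chains}

Let $F\in\OO$, $\chi\in\fC$ and $j\ge1$. Let $Z_1=\dots=Z_{j-1}=R$. Let $Z_0$ be either $R$ or some $S_p^-$, and let $Z_j$ be either $R$ or some $S_q^+$. On these spheres, $\rho^-_\chi$ and $\rho^+$ denote the inclusion maps. The corresponding \emph{chain space} of \emph{length} $j$ is the set of points $(w_0,\dots,w_j)\in Z_0\times\dots\times Z_j$, called \emph{chains}, such that
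\begin{equation}\label{chain}
\kappa_F\big(\rho^-_\chi(w_{i-1})\big)=\rho^+(w_i)\qquad(i=1,\dots,j)\;.
\end{equation}
The \emph{cyclic chain space} of length $j$ is the subset of $R^j$ defined by~\eqref{chain} with $w_0=w_j$. It is included among the chain spaces. The number of chain spaces of a given length is bounded independently of the length.

The two sides of~\eqref{chain} define a map to $(\Sigma^+\times\Sigma^+)^j$. The chain space is called \emph{regular} if this map is transverse to the product of the diagonals, and remains so when any of the factors $R$ are replaced by $\partial R$. Then it is a compact manifold with corners, of dimension at most $n-1$. We measure its volume with the product metric; in dimension zero, this is its cardinality.

If $\chi$ is a spline, chains can be described with the following sites.
\begin{itemize}
\item The site $V'$ consists of the triples $(w,s,y)$, where $w=(\tau,u,v)$ belongs to the domain of one of the maps~\eqref{rho}, $s\in\R$, $y\in U^+$, and
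\[
\pi^+(y)=\rho^+(w)\;,\qquad b:=(1-s)\,\rho^-(w)+s\,P\rho^+(w)\in U^-\;.
\]
Its input is $y$ and its output is $\pi^-(b)$.
\item The site $V''$ consists of the pairs $(w,y)\in\Sigma^+\times U^+$ with $\pi^+(y)=w$ and $P(w)\in U^-$. Its input is $y$ and its output is $\pi^-P(w)$.
\item The site of $S_q^+$ consists of the pairs $(w,y)\in S_q^+\times U^+$ with $\pi^+(y)=w$, and has input $y$. The site of $S_p^-$ is this sphere, with the inclusion as output.
\end{itemize}
In the first entry of a non-cyclic chain, the variable $y$ is dropped. Inputs and outputs that are not used are taken to be zero. All of these sets are Nash manifolds because $\pi^+$ is a Nash submersion. This finite list of sites does not depend on $\chi$ or $F$.

Consider a chain $(w_i)$. If $w_i\in R$ and $\tau(w_i)\ge3\delta/4$, we identify $w_i$ with $\rho^+(w_i)$ and use the site $V''$. If $\tau(w_i)<3\delta/4$, choose a polynomial $\sfp_i$ with the same value and the same derivative as $\chi$ at $\tau(w_i)$, and use the site
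\[
V'(\sfp_i)=\{\,(w,s,y)\in V'\mid s=\sfp_i(\tau)\,\}\;.
\]
Put $y_i=y_F(\rho^-_\chi(w_{i-1}))$. In this way, the chain determines a zero of the map $E_F$ of~\eqref{E_F} for these sites.

The linearizations also correspond to each other. Indeed, $\partial_yF$ is invertible, so the $i$th component of $E_F$ can be replaced with $y_i-y_F(\so(v_{i-1}))$. The variations of $y_i$ with $w_i$ fixed fill the kernel of $d\pi^+$. Modulo this kernel, we get the linearization of~\eqref{chain}. Therefore:
\begin{equation}\label{equivalence}
\parbox{0.82\textwidth}{$dE_F$ is surjective if and only if~\eqref{chain} is transverse at the chain; and the projection to the variables $w_i$ maps $\ker dE_F$ isomorphically onto the space of solutions of the linearization of~\eqref{chain}.}
\end{equation}
The same holds if some entries are restricted to level sets $\{\tau=\tau_0\}$, using the corresponding Nash submanifolds of $V'(\sfp_i)$ as sites.

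\begin{lem}\label{l: spline}
Let $\chi\in\fC$ be a spline with set of knots $K\subset(0,3\delta/4)$. For almost every $F\in\OO$, all chain spaces of $(F,\chi)$ are regular, and every chain with entries in $R$ has at most $n-1$ entries with $\tau\in K$.
\end{lem}

\begin{proof}
We can take the polynomials $\sfp_i$ among the finitely many pieces of $\chi$. So finitely many sites are involved, including those given by the level sets $\{\tau=\tau_0\}$ for $\tau_0\in K\cup\{0\}$. Apply Proposition~\ref{p: transversality} to the countably many finite sequences of these sites. By~\eqref{equivalence}, for almost every $F$, the equations~\eqref{chain} are transverse, even if any of the entries are restricted to such level sets. This gives regularity. The chains in $R^{j+1}$ form a manifold of dimension $n-1$, and every restriction to a level set lowers the dimension by one. So $n$ restrictions leave no solutions.
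\end{proof}

\section{Growth of the chain spaces}\label{s: growth}

The goal of this section is the following result.

\begin{prop}\label{p: growth}
There is a $C^\infty$ function $\chi\in\fC$ and a Borel set $\GG\subset\OO$ of full measure with the following property. For every $F\in\GG$, all chain spaces of $(F,\chi)$ are regular, and there is some $C$ such that those of length $j$ have volume at most $C^j$, for all $j\ge1$.
\end{prop}

\subsection{Preliminaries on iterated convolutions}\label{ss: convolutions}

Let $a_0=\delta/5$, and let $a_1,a_2,\dots$ be positive numbers with $a_{j+1}\le a_j/2$. Define
\[
\chi_{j+1}(\tau)=\frac1{a_{j+1}}\int_0^{a_{j+1}}\chi_j(\tau-s)\,ds\;,\qquad K_{j+1}=K_j\cup(K_j+a_{j+1})\;.
\]
Then $\chi_j\in\fC$ is a spline of class $C^{r+j}$, with knots in $K_j$ and pieces of degree at most $d_0+j$. Moreover $|K_j|\le2^j|K_0|$. Let
\[
N_j=K_j+[0,2a_{j+1}]\subset(0,3\delta/4)\;.
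\]
The functions $\chi_j$ converge to some $\chi_\infty\in\fC$. For $l\le j\le\infty$, the function $\chi_j$ is the convolution of $\chi_l$ with a probability measure supported in $[0,2a_{l+1}]$. This has three consequences. First, $\chi_\infty$ is $C^\infty$. Second,
\begin{equation}\label{close}
\|\chi_j-\chi_l\|_{C^1}\le2a_{l+1}\|\chi_0\|_{C^2}\qquad(l\le j\le\infty)\;.
\end{equation}
Third, $\chi_j$ is a polynomial of degree at most $d_0+l$ on each component of $\R\setminus N_l$, and there are at most $2^l|K_0|+1$ components.

\subsection{Choice of the widths}\label{ss: widths}

We choose the numbers $a_{j+1}$ by induction on $j\ge0$, together with compact sets $\KK_j\subset\OO$. Suppose $\chi_j$ is defined. Take a compact set $\KK_j$ such that $\OO\setminus\KK_j$ has measure at most $2^{-j}$, and such that the conclusions of Lemma~\ref{l: spline} hold for $(F,\chi_j)$ whenever $F\in\KK_j$. Then take $a_{j+1}\le a_j/2$ so small that the following holds for all $F\in\KK_j$ and all $\chi'\in\fC$ with $\|\chi'-\chi_j\|_{C^1}\le2a_{j+1}\|\chi_0\|_{C^2}$.
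\begin{enumerate}[{\rm(A)}]
\item\label{A: stable} The chain spaces of $(F,\chi')$ of length at most $j$ are regular. Their volumes exceed those of the corresponding chain spaces of $(F,\chi_j)$ by at most $1$.
\item\label{B: rare} Every chain of $(F,\chi')$ with entries in $R$ and length at most $2^j$ has at most $n$ entries with $\tau\in N_j$.
\end{enumerate}

Both requirements involve finitely many chain spaces, defined in compact manifolds. For~\ref{A: stable}, the implicit function theorem shows that regularity is an open condition on $(F,\chi')$, using the $C^1$ topology for $\chi'$. It also shows that a regular chain space varies continuously in the $C^1$ sense, and hence so does its volume. Uniformity in $F$ follows from the compactness of $\KK_j$.

If~\ref{B: rare} failed for arbitrarily small $a_{j+1}$, we could pass to a limit of the offending data. This would give some $F\in\KK_j$ and a chain of $(F,\chi_j)$ with more than $n$ entries in $\{\tau\in K_j\}$, contradicting the choice of $\KK_j$. Here it is essential that $R$ is compact, so that broken orbits are counted as chains.

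Finally, let
\[
\chi=\chi_\infty\;,\qquad\GG=\bigcup_{l_0\ge0}\ \bigcap_{l\ge l_0}\KK_l\;.
\]
By the Borel--Cantelli lemma, $\GG$ has full measure in $\OO$.

\subsection{The volume estimate}\label{ss: estimate}

\begin{proof}[Proof of Proposition~\ref{p: growth}]
Fix $F\in\GG$, and $l_0\ge1$ such that $F\in\KK_l$ for all $l\ge l_0$. By~\eqref{close} and~\ref{A: stable}, all chain spaces of $(F,\chi)$ are regular; in particular, their volumes are finite. For the same reason, it is enough to prove that, for $j\ge l_0$, every chain space $\mathcal{Z}$ of length $j$ of $(F,\chi_j)$ has volume at most $C^j$. From now on, $C$ is independent of $j$.

Define the \emph{level} of $w\in R$ as the least $l\in\{0,\dots,j-1\}$ such that $\tau(w)\notin N_l$, or as $j$ if there is no such $l$. Entries in the spheres $S_p^\pm$ are given level $0$. By Section~\ref{ss: convolutions}, for every $l\le j$, there is a set $\LL_l$ of at most $2^l|K_0|+1$ polynomials, of degree at most $d_0+l$, with the following property: if $w\in R$ has level $l$, then $\chi_j$ agrees to first order at $\tau(w)$ with some element of $\LL_l$.

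We first bound the sum of the levels $l_i'$ of the entries $w_i$ of a chain in $\mathcal{Z}$. An entry of level greater than $l$ satisfies $\tau\in N_l$. Suppose $l_0\le l<j$, and split the entries that lie in $R$ into blocks of at most $2^l$ consecutive ones. By~\eqref{close} and~\ref{B: rare}, every block has at most $n$ entries with $\tau\in N_l$. Hence
\begin{align}
\sum_il'_i=\sum_{l=0}^{j-1}\#\{\,i\mid l'_i>l\,\}
&\le l_0(j+1)+\sum_{l=l_0}^{j-1}n\Big(\frac{j+1}{2^l}+1\Big)\notag\\
&\le A(j+1)\;,\label{levels}
\end{align}
where $A=l_0+3n$.

Now give a \emph{label} to every chain in $\mathcal{Z}$. For each entry, the label records its level $l'_i$, its site from the finite list of Section~\ref{ss: chains}, and, if this site is $V'$, the first polynomial $\sfp_i\in\LL_{l'_i}$ (in some fixed order) that agrees with $\chi_j$ to first order at $\tau(w_i)$. The labels partition $\mathcal{Z}$ into Borel sets. Let $\mathcal{Z}'$ be one of them, and let $e=\dim\mathcal{Z}\le n-1$.

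On $\{\tau\le3\delta/4\}$, use the components of $(\tau,u,v)$ as coordinate functions. On $\{\tau\ge3\delta/4\}$ and on the spheres, use the Euclidean coordinates of $\R^m$. These are bounded functions that define immersions of those compact sets. Altogether we get at most $C(j+1)$ functions $\xi$ on $\mathcal{Z}'$. For an ordered set $I$ of $e$ of them, let $\xi_I:\mathcal{Z}'\to\R^e$ be the corresponding map. By the Cauchy--Binet formula and the area formula,
\begin{equation}\label{area}
\vol(\mathcal{Z}')\le C\sum_I\int_{\mathcal{Z}'}|d\xi_I|\le C(j+1)^{n-1}\sup_{I,\,\xi^0}n(I,\xi^0)\;.
\end{equation}
Here $n(I,\xi^0)$ is the number of points of $\mathcal{Z}'$ where $\xi_I=\xi^0$ and $d\xi_I$ is injective on the tangent space of $\mathcal{Z}$. If $e=0$, then $I$ is empty and this is the cardinality of $\mathcal{Z}'$.

By~\eqref{equivalence}, each of these points gives a nondegenerate solution of the system
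\[
s_i=\sfp_i(\tau_i)\ \ \text{(for the entries in $V'$)}\;,\qquad E_F=0\;,\qquad\xi_I=\xi^0\;,
\]
on a product of sites from the fixed finite list. Different points give different solutions. Apply Lemma~\ref{l: Bezout}, taking as fixed functions the coordinates $\xi$, the variable $s$, and the components of $\si$ and $\so$. The $mj$ components of $E_F$ have degree at most $2D$, and so
\begin{equation}\label{label bound}
n(I,\xi^0)\le C^{j+1}(2D)^{mj}\prod_i(d_0+l'_i)\;.
\end{equation}

For a given sequence of levels, there are at most $\prod_i2(2^{l'_i}|K_0|+1)$ labels. By~\eqref{area} and~\eqref{label bound}, their total contribution to $\vol(\mathcal{Z})$ is at most $C^{j+1}4^{\sum_il'_i}$. By~\eqref{levels}, this is at most $C^{j+1}4^{A(j+1)}$. The number of sequences of at most $j+1$ levels, of fixed length, satisfying~\eqref{levels} is at most
\[
\binom{(A+1)(j+1)}{j+1}\le2^{(A+1)(j+1)}\;.
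\]
Therefore $\vol(\mathcal{Z})\le C^j$.
\end{proof}

\section{Density of exponential growth}\label{s: proofs}

\begin{proof}[Proof of Theorems~\ref{t: fields} and~\ref{t: families}]
It is enough to approximate the family $X_t$ in the $C^r$ topology, for any given $r\ge2$. Make the choices of Section~\ref{ss: approximation}, and take $\chi$ and $\GG$ from Proposition~\ref{p: growth}. For every $t\in Q$, we have $F_t+G\in\GG$ for almost every $G$ with $|G|<\epsilon$. By Fubini's theorem, there is some $G$ such that $F_t+G\in\GG$ for almost every $t$. With this $G$, the family~\eqref{kappa'} is $C^\infty$ and $C^r$-close to $\kappa_t$. Let $X'_t$ be the family given by Lemma~\ref{l: gluing}.

Fix $t$ with $F=F_t+G\in\GG$, and write $X'=X'_t$. We identify the orbits of $X'$ in $W$ with those of $X$ by a diffeomorphism of $W$, which changes volumes by a bounded factor. Then the first return map of $X'$ to $\Sigma^+$ is $\kappa'_t\sigma$. On $\mathring R$, it satisfies
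\[
\kappa'_t\sigma\rho^+=\kappa_F\,\omega_\chi\,\rho^-=\kappa_F\,\rho^-_\chi\;.
\]
Moreover $\kappa'_t=\kappa_F$ on every $S_p^-$. Thus the chains of $(F,\chi)$ without entries in $\partial R$ correspond bijectively to the pieces of orbits of $X'$, and the length of a chain is the number of crossings with $\Sigma$.

Every nonconstant orbit from $p$ to $q$ crosses $\Sigma$, and so it is given by a chain with $Z_0=S_p^-$ and $Z_j=S_q^+$. The maps $\rho^+$ and $\rho^-_\chi$ are local diffeomorphisms on $\mathring R$. Hence regularity at this chain means that the image of $S_p^-$ by the flow is transverse to $S_q^+$. This gives~\ref{a: Smale}. In the same way, a closed orbit $c$, traversed $k$ times, gives a cyclic chain, and regularity there means that $1-P_c^k$ is invertible. This gives~\ref{a: simple}.

By~\eqref{crossings}, the instantons and closed orbits with $|\eta(\gamma)|\le T$ give distinct points of zero-dimensional chain spaces of length at most $C(T+1)$. So~\ref{a: count} follows from Proposition~\ref{p: growth}.

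Finally, let $k=\ind(p)\ge1$. By~\eqref{crossings}, the set $\{|h_p^-|\le T\}$ is covered by the compact disk bounded by $S_p^-$ and the orbits in $W$ that follow the first $C(T+1)$ crossings of $W_p^-$ with $\Sigma$. The points of the $j$th crossing are the last entries of chains of length $j$ with $Z_0=S_p^-$, and with $Z_j=R$ or $Z_j=S_q^+$ for some $q$. The projection to the last entry does not increase volumes, and these chain spaces have dimension at most $k-1$. So, by Proposition~\ref{p: growth} and Lemma~\ref{l: saturation}, the orbits that follow the $j$th crossing have $k$-dimensional volume at most $C^j$. Summing over $j$, we get~\ref{a: volume} for $W_p^-$. The case of $W_p^+$ follows in the same way, using the first entries of the chains with $Z_j=S_p^+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t: metrics}]
The field $X=-\eta^\sharp$ satisfies~\ref{a: Lyapunov}. If the metric is standard, then $X$ has Morse-type zeros, and so it satisfies~\ref{a: linear}. Otherwise, Lemma~\ref{l: rational} gives~\ref{a: linear} after a small perturbation of the metric. Approximate $X$ by the fields given by Theorem~\ref{t: fields}. In its proof, they agree with $X$ outside a fixed compact subset of $M\setminus\XX$, which contains the collar of Lemma~\ref{l: gluing}. By Lemma~\ref{l: gradient}, they are the negative gradients of $\eta$ for metrics that converge to the given one and agree with it around $\XX$.
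\end{proof}

\section{The small complex and the zeta invariant}\label{s: zeta}

Theorem~\ref{t: zeta} is proved here, with the notation and hypotheses of Section~\ref{ss: intro zeta}.

\subsection{The small complex}\label{ss: small}

\begin{proof}[Proof of Theorem~\ref{t: zeta}~\ref{i: iso}]
Absolute convergence for $\mu\gg0$ follows from~\ref{a: volume} and~\ref{a: count}. Once it is known, $\bfd_z^2=0$ and $\Phi_zd_z=\bfd_z\Phi_z$ by \cite[Propositions~9 and~11]{BH2008}.

Take disjoint Morse charts $U_p$ where $g$ is Euclidean and $\eta=dh_p$, with $h_p=(|x^+|^2-|x^-|^2)/2$. For $k=\ind(p)$, let
\[
e_{p,z}=a_\mu^{-1}\,\psi_p\,e^{-i\nu h_p-\mu|x|^2/2}\,dx^-_1\wedge\dots\wedge dx^-_k\;.
\]
Here $\psi_p$ is a cutoff function equal to $1$ around $p$, and $a_\mu=(\pi/\mu)^{n/4}+O(e^{-c\mu})$ is the normalizing constant. Let $P_{z,\sm}$ be the orthogonal projection to $E_{z,\sm}$. By \cite[Corollaries~4.8 and~4.9]{AKL-zeta}, for $\mu\gg0$ and all $\nu$, the forms $P_{z,\sm}e_{p,z}$ are a base of $E_{z,\sm}$, and
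\[
\|P_{z,\sm}e_{p,z}-e_{p,z}\|_{L^\infty}\le e^{-c\mu}\;.
\]

Let $B_q$ be the local unstable disk of $q$ in $U_q$. We have $h_q^-\le-c$ on $W_q^-\setminus B_q$. So, by~\ref{a: volume}, the integral of $e^{\mu h_q^-}$ is $O(1)$ on $W_q^-$, and $O(e^{-c\mu})$ on $W_q^-\setminus B_q$. Since $\|e_{p,z}\|_{L^\infty}=O(\mu^{n/4})$, it follows that, for $p$ and $q$ of index $k$,
\begin{align*}
\int_{W_q^-}e^{zh_q^-}P_{z,\sm}e_{p,z}&=\int_{B_q}e^{zh_q^-}e_{p,z}+O(e^{-c\mu})\\
&=\pm\delta_{pq}\Big(\frac\pi\mu\Big)^{k/2-n/4}+O(e^{-c\mu})\;,
\end{align*}
uniformly in $\nu$, for a possibly smaller $c>0$. This matrix is invertible for $\mu\gg0$.
\end{proof}

\subsection{The zeta invariant}\label{ss: zeta}

For an acyclic finite dimensional complex with a distinguished base, let $\sT$ be its Reidemeister torsion, normalized so that
\[
|\sT|^2=\prod_k{\det}'(\bfd^*_{k-1}\bfd_{k-1})^{(-1)^k}\;.
\]
Here $\bfd_{k-1}$ is the differential from degree $k-1$ to degree $k$, and $\det'$ is the product of the nonzero eigenvalues. The torsion is an alternating product of minors of the differential. For a holomorphic family of such complexes, $\partial_z\log\sT=\Str((\partial_z\bfd_z)\bfd_z^{-1})$.

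\begin{proof}[Proof of Theorem~\ref{t: zeta}~\ref{i: formula}]
Since the Novikov numbers vanish, $\Delta_z$ is invertible for $\mu\gg0$ \cite[Section~2.1.2]{AKL-zeta}. By part~\ref{i: iso}, the complex $(\bfC^\bullet,\bfd_z)$ is then acyclic. Let $\sT_X(z)$ be its torsion. Take also a Smale gradient $Y$ of a Morse function, with Morse-type zeros. Let $\sT_Y(z)$ be the torsion of its finite Morse complex, twisted by $z\eta$ as in~\eqref{bfd_z}. It computes the Reidemeister torsion of $M$ with these coefficients.

Let $\theta(s,z)=-\Str(\sN\Delta_z^{-s})$, where $\sN$ is the degree operator. By \cite[Section~3.6]{AKL-zeta},
\[
\partial_z\Str\big(\sN e^{-u\Delta_z}\big)=-u\Str\big({\eta\wedge}\,\delta_ze^{-u\Delta_z}\big)\qquad(u>0)\;.
\]
Taking Mellin transforms, we get $\partial_z\theta(s,z)=s\,\zeta(s+1,z)$, and therefore $\zeta(1,z)=\partial_z\partial_s\theta(0,z)$. The Bismut--Zhang theorem \cite[Theorem~0.2]{BismutZhang1992}, applied to the flat line bundle defined by $z\eta$, states that $\partial_s\theta(0,z)-2\log|\sT_Y(z)|$ is a real constant times $\mu$. Hence, for some $\bfc_0\in\R$,
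\begin{equation}\label{BZ}
\zeta(1,z)=\bfc_0+\partial_z\log\sT_Y(z)\;.
\end{equation}

The theorem of Hutchings and Lee \cite{HutchingsLee1999}, in the form for closed 1-forms proved in \cite{Hutchings2002}, states that the torsion of $M$ is the product of the torsion of the Novikov complex and the zeta function of the closed orbits, up to sign and a monomial. Thus, for some $\lambda\in\R$,
\begin{equation}\label{HL}
\sT_Y(z)=\pm e^{\lambda z}\,\sT_X(z)\,\exp\bigg(\sum_c\sum_{k\ge1}\frac{\epsilon_c(k)}k\,e^{kz\eta(c)}\bigg)
\end{equation}
as formal Dirichlet series. By~\ref{a: count}, the last series and all minors of $\bfd_z$ converge absolutely for $\mu\gg0$. A minor that is nonzero as a formal series has no zeros for $\mu\gg0$, because its leading term dominates. So~\eqref{HL} is an equality of holomorphic functions on a half-plane. Take its logarithmic derivative and use~\eqref{BZ}. The result follows with $\bfc=\bfc_0+\lambda$.
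\end{proof}

\appendix

\section{Perturbations of the metric}\label{s: metrics}

Let $\eta$ be a Morse form. We work with the dual metric $g^{-1}$, so that $\eta^\sharp=g^{-1}\eta$.

\begin{lem}\label{l: rational}
The metrics for which $-\eta^\sharp$ satisfies~\ref{a: linear} are $C^\infty$-dense.
\end{lem}

\begin{proof}
The linear part of $X=-\eta^\sharp$ at a zero $p$ is $A=-g_p^{-1}H$, where $H$ is the Hessian of $\eta$. Its eigenvalues are real and nonzero. Rescaling $g_p$ along its eigenvectors, we can make them linearly independent over $\Q$. By Sternberg's theorem \cite{Sternberg1958}, there are then smooth coordinates where $X=Ax$, with $A$ diagonal. Since $HA$ is symmetric and the entries of $A$ are distinct, $H$ is diagonal too.

Write $\eta=\sum_i\xi_i\,dx_i$. The functions $\xi_i$ are also coordinates around $p$, and $x=H^{-1}\xi+O(|\xi|^2)$. Let $e_1,\dots,e_n$ be the canonical base of $\R^n$. For a diagonal matrix $B$, we can write
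\[
Bx=BH^{-1}\xi+\sum_{i,j,k}c_{ijk}\,\xi_j\xi_k\,e_i\;,
\]
where the smooth functions $c_{ijk}$ depend linearly on $B$. Let $E_{ij}=e_i\otimes e_j+e_j\otimes e_i$. The symmetric tensor
\[
S_B=BH^{-1}+\frac12\sum_{i,j,k}c_{ijk}\,(\xi_kE_{ij}+\xi_jE_{ik}-\xi_iE_{jk})
\]
satisfies $S_B\xi=Bx$. Take a fixed cutoff function $\psi$ equal to $1$ around $p$. For the dual metric $g^{-1}-\psi S_B$, the negative gradient of $\eta$ is $(A+B)x$ around $p$. This dual metric converges to $g^{-1}$ as $B\to0$, and $B$ can be chosen so that $A+B$ has rational entries.
\end{proof}

\begin{lem}\label{l: gradient}
Let $X=-\eta^\sharp$, and let $K$ be a compact set without zeros of $\eta$. If $X'$ agrees with $X$ outside $K$ and is close enough to $X$, then $X'$ is the negative gradient of $\eta$ for a metric that agrees with $g$ outside $K$. This metric converges to $g$ in the $C^r$ topology as $X'\to X$ in the $C^r$ topology.
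\end{lem}

\begin{proof}
Let $Y=\eta^\sharp$ and $V=X-X'$. The symmetric tensor
\[
S=\frac{V\otimes Y+Y\otimes V}{\eta(Y)}-\frac{\eta(V)}{\eta(Y)^2}\,Y\otimes Y
\]
is smooth, is supported in $K$, and satisfies $S\eta=V$. Take the dual metric $g^{-1}+S$.
\end{proof}

\end{document}
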